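\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsfonts, amssymb}
\usepackage[breaklinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\cov}{\mathrm{Cov}}
\newcommand{\tv}{d_{\textup{TV}}}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\tp}{\tilde{\phi}}
\newcommand{\mg}{\mathcal{G}}
\newcommand{\mk}{\mathcal{K}}
\numberwithin{equation}{section}

\begin{document}
\title[CLT for an elastic interface]{Central limit theorem for the free energy of an elastic interface in a random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Elastic manifold, minimal surface in random environment, central limit theorem, Gibbs state, Stein's method}
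\subjclass[2020]{82B44, 60K35, 60F05}

\begin{abstract}
We study a real-valued elastic interface over $\zz^d$ in a stationary Gaussian potential. For $d\ge5$, at every disorder strength and every temperature including zero, we prove a central limit theorem for the free energy under arbitrary boundary conditions. We also show that there is exactly one centered covariant Gibbs state, and that averages of the height over cubes of side $r$ have order $r^{(4-d)/2}$, as predicted by Larkin's theory.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Lambda$ be a finite subset of $\zz^d$, with outer vertex boundary $\partial\Lambda$. An \emph{environment} is a family $\eta=(\eta_x)_{x\in\zz^d}$ of functions from $\rr$ to $\rr$, and an \emph{interface} is a function $\phi:\zz^d\to\rr$. The energy of $\phi$ in $\Lambda$ is
\[
H_\Lambda(\phi):=\frac12\sum_{\{x,y\}}(\phi_x-\phi_y)^2+\sum_{x\in\Lambda}\eta_x(\phi_x),
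\]
where the first sum runs over the nearest-neighbor edges that meet $\Lambda$. A boundary condition fixes $\phi$ outside $\Lambda$. For $\beta\in(0,\infty)$, the Gibbs measure has density proportional to $e^{-\beta H_\Lambda}$ on $\rr^\Lambda$, and the free energy is
\[
F:=-\frac1\beta\log\int_{\rr^\Lambda}e^{-\beta H_\Lambda(\phi)}\,d\phi.
\]
For $\beta=\infty$, we let $F$ be the minimum of $H_\Lambda$. The Gibbs measure is then the point mass at the minimizer, which is almost surely unique in our setting. Expectation under the Gibbs measure is denoted by $\av{\cdot}$.

Throughout the paper, the $\eta_x$ are independent copies of a centered stationary Gaussian process with continuously differentiable paths and covariance
\[
K(t):=\ee(\eta_0(0)\eta_0(t))=\int e^{i\xi t}\rho(d\xi).
\]
Put $\kappa:=-K''(0)=\int\xi^2\rho(d\xi)$. We assume that
\begin{equation}\label{spec}
\rho(\{\xi:0<|\xi|<\epsilon\})>0\quad\text{for every }\epsilon>0.
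\end{equation}
This holds, for instance, if $K$ is nonzero and has compact support, as it does for white noise smoothed by a bump function. Condition \eqref{spec} is used only for lower bounds. The size of $K$ is arbitrary.

This is the one-component elastic manifold, a standard model for a domain wall pinned by impurities~\cite{hh85, fisher86}. Larkin~\cite{larkin70} studied the approximation in which each $\eta_x$ is replaced by a linear function with a random slope. That model is explicitly solvable, and its heights at scale $r$ have order $r^{(4-d)/2}$. The true Hamiltonian is not convex, and the approximation is known to give wrong exponents below dimension four. Above dimension four, the interface is expected to be flat, with Gaussian fluctuations and with Larkin's exponent~\cite{el77, fisher86}.

The closest rigorous work is that of Dembin, Elboim, Hadas and Peled~\cite{dehp}, who studied the ground state, allowing vector-valued heights and more general potentials. They proved that the interface delocalizes for $d\le4$ and that its height is tight for $d\ge5$. They also established scaling relations between the fluctuations of the height and of the energy. Tightness gives infinite-volume limits along subsequences. It does not say whether these limits agree, or what the limiting law of the energy is. More is known for related models. For integer-valued interfaces and for the disordered ferromagnet, localized states have been constructed at weak disorder~\cite{bk94, bgp}. For linear potentials, where the Hamiltonian is convex, uniqueness and sharp height estimates are proved in~\cite{ck15, dhp23}. To our knowledge, for the present model the central limit theorem, the uniqueness of the limiting state and Larkin's exponent were open at every nonzero disorder strength. We prove all three for $d\ge5$.

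\begin{thm}\label{clt}
Let $d\ge5$ and $\beta\in(0,\infty]$. Let $\Lambda_n$ be finite nonempty subsets of $\zz^d$ with $|\partial\Lambda_n|=o(|\Lambda_n|)$. Let $F_n$ be the free energy in $\Lambda_n$ under an arbitrary deterministic boundary condition, which may depend on $n$. There is a constant $\sigma^2\in(0,\infty)$, determined by $d$, $\beta$ and $K$, such that $\var(F_n)/|\Lambda_n|\to\sigma^2$ and the law of
\[
\frac{F_n-\ee(F_n)}{\sqrt{|\Lambda_n|}}
\]
converges to $\mathcal N(0,\sigma^2)$ in total variation.
\end{thm}

A formula for $\sigma^2$ is given in \eqref{sigma}. It involves the infinite-volume state, which we describe next. When $\beta<\infty$, a probability measure on $\rr^{\zz^d}$ is a \emph{Gibbs measure} for $\eta$ if its conditional laws in finite sets are the measures defined above. When $\beta=\infty$, we require instead that it be supported on \emph{ground configurations}, that is, interfaces whose energy cannot be lowered by a change at finitely many sites.

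A \emph{covariant state} is a measurable map $\eta\mapsto\mu_\eta$ such that $\mu_\eta$ is almost surely a Gibbs measure for $\eta$, and such that the joint law of $\eta$ and a sample $\phi$ from $\mu_\eta$ is translation invariant. A translation invariant field $\phi$, or the corresponding state, is \emph{centered} if $\ee(\phi_0^2)<\infty$ and the average of $\phi$ over $[-r,r]^d\cap\zz^d$ tends to zero in $L^2$ as $r\to\infty$. We write $(\tau_x\phi)_y=\phi_{x+y}$, and similarly for $\eta$.

\begin{thm}\label{state}
Let $d\ge5$ and $\beta\in(0,\infty]$. Up to null sets, there is exactly one centered covariant state $\mu$. If $\beta=\infty$, then $\mu_\eta$ is almost surely a point mass. Moreover, let $\Lambda_n$ be as in Theorem~\ref{clt}, and let $\av{\cdot}_n$ be the Gibbs measure in $\Lambda_n$ with zero boundary condition. Then for every bounded continuous function $h$ of finitely many heights,
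\begin{equation}\label{conv}
\lim_{n\to\infty}\frac1{|\Lambda_n|}\sum_{x\in\Lambda_n}\ee\bigl|\av{h(\tau_x\phi)}_n-\mu_{\tau_x\eta}(h)\bigr|^2=0.
\end{equation}
\end{thm}

The last theorem concerns the size of the heights. Let $(f,g)$ and $\|f\|$ be the Euclidean inner product and norm on $\rr^\Lambda$. Under zero boundary condition, the elastic part of $H_\Lambda$ is $\frac12(\phi,G_\Lambda^{-1}\phi)$, where $G_\Lambda$ is the Green's function of $\Lambda$.

\begin{thm}\label{larkin}
Let $d\ge1$ and $\beta\in(0,\infty]$. Consider a finite set $\Lambda$ with zero boundary condition, and let $f\in[0,\infty)^\Lambda$. Then
\begin{equation}\label{upper}
\ee\bigl(\av{(f,\phi)}^2\bigr)\le\kappa\|G_\Lambda f\|^2,\qquad
\ee\bigl(\av{(f,\phi)^2}-\av{(f,\phi)}^2\bigr)=\frac{(f,G_\Lambda f)}\beta.
\end{equation}
If $d\ge5$, there is a constant $c>0$, determined by $d$, $\beta$ and $K$, such that
\begin{equation}\label{lower}
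\ee\bigl(\av{(f,\phi)}^2\bigr)\ge c\|G_\Lambda f\|^2.
\end{equation}
\end{thm}

In Larkin's model with slopes of variance $\kappa$, the inequality in \eqref{upper} is an equality. Thus for nonnegative test functions his approximation is an upper bound in every dimension, and it has the right order when $d\ge5$. In particular, let $d\ge5$ and let $Q$ be a cube of side $r$ whose concentric cube of side $3r$ lies in $\Lambda$. By the standard Green's function estimates, the average of $\phi$ over $Q$ has second moment comparable to $r^{4-d}$. The concentration argument of~\cite{dehp} gives the weaker upper bound $r^{(4-d)/2}$ for this second moment. For $d=4$ and a box of side $L$, \eqref{upper} bounds the typical height by a multiple of $\sqrt{\log L}$, improving the bound of order $\log L$ in~\cite{dehp}.

The proof of Theorem~\ref{clt} is built on the idea behind Chatterjee's central limit theorem for the random field Ising model~\cite{cha19}. For Stein's method to apply, it is enough that most partial derivatives of the free energy can be approximated by local functions of the disorder. No rate is required, so the approximation can come from a soft monotonicity argument. Related uses of uniqueness to obtain a central limit theorem appear in~\cite{kr24}. A different approach, specific to two dimensions, is developed in~\cite{su26}.

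In~\cite{cha19}, the approximation comes from the maximality of the plus boundary condition. Here the heights are unbounded and no boundary condition is maximal, so we use monotonicity in two other ways. First, combined with a Gaussian identity, it gives \eqref{upper}, which forces every limiting state to be centered. Second, it prevents two stationary states from crossing, so that two centered states must coincide.

Several questions are left open. The convergence in \eqref{conv} is averaged over sites, and we do not prove convergence at a prescribed site. Theorem~\ref{larkin} suggests that the rescaled height field converges to a multiple of the Gaussian field with covariance $\Delta^{-2}$, but we obtain only the order of its fluctuations. Finally, we have no rate in Theorem~\ref{clt}, and our arguments do not apply to vector-valued heights.

\section{Technique}\label{tech}
In this section and the next, the boundary condition is zero. For $f\in\rr^\Lambda$, let $F(\eta,f)$ and $\av{\cdot}_{\eta,f}$ be the free energy and the Gibbs measure of the Hamiltonian $H_\Lambda(\phi)-(f,\phi)$. The function $F(\eta,f)$ is concave in $f$. Let
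\[
M:=1+\sum_{x\in\Lambda}\sup_{t\in\rr}\frac{|\eta_x(t)|}{1+|t|}.
\]
The supremum of $|\eta_x|$ over a unit interval has Gaussian tails, so $M$ has finite moments of all orders. Since the elastic energy is a positive definite quadratic form,
\begin{equation}\label{crude}
|F(\eta,f)|\le CM^2,
\end{equation}
where $C$ depends only on $\Lambda$, $f$ and a lower bound for $\beta$.

We begin with the statistical tilt symmetry~\cite{svbo88}, which is also the starting point of~\cite{dehp}. For $s\in\rr^\Lambda$, define the environment $S_s\eta$ by $(S_s\eta)_x(t):=\eta_x(t+s_x)$ for $x\in\Lambda$. It has the same law as $\eta$. If $s=G_\Lambda f$, then completing the square gives
\begin{equation}\label{tilt}
F(\eta,f)=F(S_s\eta,0)-\tfrac12(f,s),\qquad
\av{h(\phi)}_{\eta,f}=\av{h(\phi+s)}_{S_s\eta,0}.
\end{equation}

This implies the uniqueness of the minimizer. Indeed, let $\beta=\infty$ and let $\phi$ and $\phi'$ both minimize $H_\Lambda$. Then for $t>0$,
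\[
t(\phi_x-\phi_x')\le 2F(\eta,0)-F(\eta,t\delta_x)-F(\eta,-t\delta_x).
\]
By \eqref{tilt}, the right side has expectation $t^2G_\Lambda(x,x)$. Dividing by $t$ and letting $t\to0$ shows that the minimizer is almost surely unique. By \eqref{tilt}, the same is true for each fixed $f$.

The model is monotone because of the inequality
\begin{equation}\label{submod}
(a\wedge a'-b\wedge b')^2+(a\vee a'-b\vee b')^2\le(a-b)^2+(a'-b')^2.
\end{equation}
It implies that if $f\le f'$, then $\av{\cdot}_{\eta,f}$ is stochastically dominated by $\av{\cdot}_{\eta,f'}$. For $\beta<\infty$ this is the Holley--Preston inequality~\cite{preston74}. For $\beta=\infty$, \eqref{submod} shows that the pointwise minimum of the two minimizers is a minimizer for $f$, and we use uniqueness.

Next we recall the form of Stein's method that we need.

\begin{lmm}[\cite{cha09}, in the form given in \cite{cha19}]\label{stein}
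Let $Z$ and $Z'$ be independent standard Gaussian vectors in $\rr^N$. Let $w:\rr^N\to\rr$ be differentiable, with $w(Z)$ and $\nabla w(Z)$ in $L^4$, and suppose that $v:=\var(w(Z))>0$. Put
\[
T:=\int_0^1\nabla w(Z)\cdot\nabla w(\theta Z+\sqrt{1-\theta^2}Z')\,d\theta.
\]
Then $\ee(T)=v$, and the law of $(w(Z)-\ee w(Z))/\sqrt v$ is within total variation distance $2\sqrt{\var(T)}/v$ of $\mathcal N(0,1)$.
\end{lmm}

In our model, the derivative of the free energy with respect to $\eta_x$ is the Gibbs law of $\phi_x$. We encode it by its characteristic function
\[
m_x(\eta,f)(\xi):=\av{e^{i\xi\phi_x}}_{\eta,f},
\]
regarded as an element of $L^2(\rho)$, and we write $m_x(\eta)$ when $f=0$. Let $[\cdot,\cdot]$ and $|\cdot|_\rho$ be the inner product and norm of $L^2(\rho)$. If $a$ and $b$ are the characteristic functions of independent random variables $U$ and $U'$, then $[a,b]=\ee K(U-U')$. In particular, $|a|_\rho^2\le K(0)$. Let $\eta'$ be an independent copy of $\eta$, and put $\eta^\theta:=\theta\eta+\sqrt{1-\theta^2}\eta'$.

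\begin{lmm}\label{gauss}
Let $\beta\in(0,\infty]$.

\textup{(a)} Let $(A^0,B^0)$ and $(A^1,B^1)$ be independent pairs of environments. Suppose that each pair is jointly Gaussian and independent across sites, and that all four environments have the law of $\eta$. Put $K_x^j(u,v):=\ee(A_x^j(u)B_x^j(v))$. Then for $f,g\in\rr^\Lambda$,
\begin{align*}
&\ee(F(A^1,f)F(B^1,g))-\ee(F(A^0,f)F(B^0,g))\\
&\qquad=\int_0^1\sum_{x\in\Lambda}\ee\av{(K_x^1-K_x^0)(\phi_x,\phi_x')}_\theta\,d\theta.
\end{align*}
Here, under $\av{\cdot}_\theta$, the interfaces $\phi$ and $\phi'$ are independent samples from the Gibbs measures for $(\sqrt\theta A^1+\sqrt{1-\theta}A^0,f)$ and $(\sqrt\theta B^1+\sqrt{1-\theta}B^0,g)$.

\textup{(b)} The conclusions of Lemma~\ref{stein} hold with $F(\eta,0)$ in place of $w(Z)$, provided that its variance is positive, and with
\begin{equation}\label{tdef}
T:=\int_0^1\sum_{x\in\Lambda}[m_x(\eta),m_x(\eta^\theta)]\,d\theta.
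\end{equation}
\end{lmm}
\begin{proof}
First let $\beta<\infty$, and replace Lebesgue measure in each height variable by the measure with mass $1/N$ at each point of $N^{-1}\zz\cap[-N,N]$. The free energy is then a smooth function of finitely many Gaussian variables, with bounded first and second derivatives. Its derivative in $\eta_x(u)$ is the Gibbs probability of $\{\phi_x=u\}$. Part (a) is now the usual Gaussian interpolation formula, in which only the mixed derivatives appear because only the cross-covariances change. Part (b) is Lemma~\ref{stein}, after writing the Gaussian variables as a linear image of $Z$.

Let $N\to\infty$, and then let $\beta\to\infty$ if required. The free energies converge almost surely and the Gibbs measures converge weakly. For the second limit this uses the uniqueness of the minimizer, which applies because all interpolated environments have the law of $\eta$. The bound \eqref{crude} holds uniformly along the way, and the covariance kernels are bounded and continuous. Hence all the expectations and variances above converge. Finally, total variation distance is lower semicontinuous under weak convergence.
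\end{proof}

In part (a), take $A^1=B^1=\eta$ and take $A^0$, $B^0$ independent. This gives
\[
\cov(F(\eta,f),F(\eta,g))=\int_0^1\sum_{x\in\Lambda}\ee[m_x(\eta,f),m_x(\eta^\theta,g)]\,d\theta.
\]
The pair $(\eta,\eta^\theta)$ can be realized as two conditionally independent and identically distributed environments. So Jensen's inequality gives
\begin{equation}\label{jensen}
\ee[a(\eta),a(\eta^\theta)]\ge|\ee\, a(\eta)|_\rho^2
\end{equation}
for every bounded measurable $L^2(\rho)$-valued map $a$. Consequently,
\begin{equation}\label{firstchaos}
\var(F(\eta,f)-F(\eta,0))\ge\sum_{x\in\Lambda}|\ee\, m_x(\eta,f)-\ee\, m_x(\eta,0)|_\rho^2.
\end{equation}

The following result adapts the local approximation criterion of~\cite{cha19} to our setting.

\begin{thm}\label{criterion}
Let $|\Lambda_n|\to\infty$, and let $F_n$ and $m_x^n$ be the free energy and its derivatives in $\Lambda_n$. Suppose that there is a measurable map $m$ from environments to characteristic functions such that
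\[
\epsilon_n^2:=\frac1{|\Lambda_n|}\sum_{x\in\Lambda_n}\ee|m_x^n(\eta)-m(\tau_x\eta)|_\rho^2\to0.
\]
Then $\var(F_n)/|\Lambda_n|$ converges to $\sigma^2:=\int_0^1\ee[m(\eta),m(\eta^\theta)]\,d\theta$. If $\sigma^2>0$, then the law of $(F_n-\ee(F_n))/\sqrt{|\Lambda_n|}$ converges to $\mathcal N(0,\sigma^2)$ in total variation.
\end{thm}
\begin{proof}
Fix $k$, and let $g(\eta)$ be the conditional expectation of $m(\eta)$ given $(\eta_y)_{|y|_\infty\le k}$. By martingale convergence, $\delta_k^2:=\ee|m-g|_\rho^2\to0$ as $k\to\infty$. Let $T_n$ be the variable \eqref{tdef} for $\Lambda_n$, and let
\[
U_n:=\int_0^1\sum_{x\in\Lambda_n}[g(\tau_x\eta),g(\tau_x\eta^\theta)]\,d\theta.
\]
All the vectors involved have norm at most $\sqrt{K(0)}$. Therefore
\[
\|T_n-U_n\|_{L^2}\le2\sqrt{K(0)}\,(\epsilon_n+\delta_k)|\Lambda_n|,\qquad
\biggl|\frac{\ee(U_n)}{|\Lambda_n|}-\sigma^2\biggr|\le2\sqrt{K(0)}\,\delta_k.
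\]
The terms of $U_n$ indexed by $x$ and $y$ are independent if $|x-y|_\infty>2k$. Hence $\var(U_n)\le K(0)^2(4k+1)^d|\Lambda_n|$. Letting $n\to\infty$ and then $k\to\infty$, we find that $T_n/|\Lambda_n|\to\sigma^2$ in $L^2$. Since $\ee(T_n)=\var(F_n)$, both claims follow from Lemma~\ref{gauss}(b).
\end{proof}

\section{Proof of Theorem \ref{larkin}}\label{larkinproof}
Fix $f\ge0$ and put $s:=G_\Lambda f$, which is also nonnegative. Define
\[
X:=\av{(f,\phi)}_{\eta,0},\qquad W_t:=F(\eta,tf)-F(\eta,0).
\]
Almost surely, $W_t/t\to-X$ as $t\downarrow0$. For $\beta=\infty$ this follows from the uniqueness of the minimizer. By concavity, $W_1\le W_t/t\le-W_{-1}$ for $0<t\le1$, so by \eqref{crude} the convergence also holds in $L^2$. By \eqref{tilt}, $\ee(W_t)=-t^2(f,s)/2$. Thus $\ee(X)=0$ and
\begin{equation}\label{xvar}
\ee(X^2)=\lim_{t\downarrow0}\frac{\var(W_t)}{t^2}.
\end{equation}
Again by \eqref{tilt}, we have $\var(W_t)=2(R(0)-R(t))$, where
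\[
R(t):=\ee\bigl(F(\eta,0)F(S_{ts}\eta,0)\bigr).
\]
Covariances of this kind are the basic observables of the functional renormalization group~\cite{ledoussal10}. The point of the next lemma is that $R'$ involves a single environment, with no integral over an interpolation parameter. This is what lets us use monotonicity.

\begin{lmm}\label{rprime}
The function $R$ is differentiable, and
\[
R'(t)=\sum_{x\in\Lambda}s_x\,\ee\av{K'(\phi_x^t-\phi_x)},
\]
where, given $\eta$, the interfaces $\phi^t$ and $\phi$ are independent samples from $\av{\cdot}_{\eta,tf}$ and $\av{\cdot}_{\eta,0}$.
\end{lmm}
\begin{proof}
Apply Lemma~\ref{gauss}(a) with zero forces and with
\[
(A^1,B^1)=(\eta,S_{(t+h)s}\eta),\qquad(A^0,B^0)=(\eta',S_{ts}\eta').
\]
Then
\[
\frac{(K_x^1-K_x^0)(u,v)}h=\frac{K(v+(t+h)s_x-u)-K(v+ts_x-u)}h.
\]
Since $|K''|\le\kappa$, this converges uniformly in $u$ and $v$, as $h\to0$, to the bounded continuous function $s_xK'(v+ts_x-u)$.

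For each $\theta$, the first interpolated environment is $A:=\sqrt\theta\eta+\sqrt{1-\theta}\eta'$, which has the law of $\eta$. As $h\to0$, the second one converges to $S_{ts}A$ locally uniformly, with a uniform linear growth bound. So its Gibbs measure almost surely converges weakly to that of $S_{ts}A$. By dominated convergence,
\[
R'(t)=\sum_{x\in\Lambda}s_x\,\ee\av{K'(\phi_x'+ts_x-\phi_x)},
\]
where $\phi$ and $\phi'$ are independent samples for the environments $\eta$ and $S_{ts}\eta$. By \eqref{tilt}, $\phi'+ts$ is a sample from $\av{\cdot}_{\eta,tf}$.
\end{proof}

Let $t\ge0$. For each $u$, both functions $y\mapsto\kappa y\pm K'(y-u)$ are nondecreasing. Since $tf\ge0$, monotonicity gives
\[
\bigl|\av{K'(\phi_x-u)}_{\eta,tf}-\av{K'(\phi_x-u)}_{\eta,0}\bigr|
\le\kappa\bigl(\av{\phi_x}_{\eta,tf}-\av{\phi_x}_{\eta,0}\bigr).
\]
Integrate $u$ against the law of $\phi_x$ under $\av{\cdot}_{\eta,0}$. The second term on the left then vanishes, because $K'$ is odd. The right side has expectation $\kappa ts_x$, by \eqref{tilt}. Thus Lemma~\ref{rprime} gives
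\[
|R'(t)|\le\kappa t\|s\|^2.
\]
It follows that $\var(W_t)\le\kappa t^2\|s\|^2$. By \eqref{xvar}, this proves the inequality in \eqref{upper}.

The identity in \eqref{upper} is a standard consequence of the tilt symmetry, and it is trivial when $\beta=\infty$. For $\beta<\infty$, the second derivative of $W_t$ is $-\beta$ times the variance of $(f,\phi)$ under $\av{\cdot}_{\eta,tf}$. By \eqref{tilt}, the expectation of this variance does not depend on $t$. Now compare with $\ee(W_t)=-t^2(f,s)/2$.

Suppose from now on that $d\ge5$. We have $G_\Lambda(x,y)\le C(1+|x-y|)^{2-d}$, with $C$ depending only on $d$. Let $Q$ be any cube of side $r\ge1$, and let $f$ be the restriction of $|Q|^{-1}1_Q$ to $\Lambda$. Then $(G_\Lambda f)_y\le C(r+\mathrm{dist}(y,Q))^{2-d}$. So \eqref{upper} gives
\begin{equation}\label{cube}
\ee\Bigl\langle\Bigl(\frac1{|Q|}\sum_{x\in Q}\phi_x\Bigr)^2\Bigr\rangle\le Vr^{4-d},
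\end{equation}
where $V$ depends only on $d$, $\beta$ and $K$. In particular, $\ee\av{\phi_x^2}\le V$ for all $x$ and $\Lambda$. Hence
\begin{equation}\label{charlower}
|\ee\, m_x(\eta)(\xi)|\ge\ee\av{\cos(\xi\phi_x)}\ge\tfrac12\qquad\text{for }|\xi|\le V^{-1/2}.
\end{equation}

We return to a general $f$. By \eqref{tilt}, $\ee\, m_x(\eta,tf)(\xi)=e^{i\xi ts_x}\ee\, m_x(\eta)(\xi)$. So \eqref{firstchaos} and \eqref{charlower} give
\[
\var(W_t)\ge\frac14\sum_{x\in\Lambda}\int_{|\xi|\le V^{-1/2}}|e^{i\xi ts_x}-1|^2\rho(d\xi).
\]
Divide by $t^2$ and use \eqref{xvar}. We obtain \eqref{lower} with $c=\frac14\int_{|\xi|\le V^{-1/2}}\xi^2\rho(d\xi)$, which is positive by \eqref{spec}. This proves Theorem~\ref{larkin}.

\section{Proof of Theorem \ref{state}}\label{stateproof}
The main step is the following proposition. At zero temperature, its proof is a stationary version of the non-crossing argument of Aubry--Mather theory (see~\cite{moser86}). At positive temperature, it is a version of Sheffield's cluster swapping~\cite{sheffield05}, with a direct entropy estimate in place of the variational principle. In this section, $C$ denotes a constant that does not depend on the cube $Q$.

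\begin{prop}\label{unique}
Let $(\eta,\phi,\tp)$ have a translation invariant law, with $\phi$ and $\tp$ centered. Let $\mg$ be a $\sigma$-algebra with respect to which $\eta$ is measurable. Suppose that, given $\mg$, the interfaces $\phi$ and $\tp$ are independent and their laws are Gibbs measures for $\eta$. Then these two conditional laws are almost surely equal. If $\beta=\infty$, then $\phi=\tp$ almost surely.
\end{prop}

\begin{proof}[Proof for $\beta=\infty$]
Let $\alpha:=\phi\wedge\tp$. Let $\gamma_x\ge0$ be the largest decrease in the energy of $\alpha$ that can be obtained by changing the single height $\alpha_x$. Take a cube $Q$, and let $Q'$ be the set of even sites of $Q$ whose neighbors all lie in $Q$.

We construct a competitor for each of the two ground configurations. Replace $\phi$ by $\alpha$ inside $Q$, and then optimize the height at each site of $Q'$. Since no two sites of $Q'$ are adjacent, the second step lowers the energy by $\sum_{x\in Q'}\gamma_x$. Also replace $\tp$ by $\phi\vee\tp$ inside $Q$. Neither competitor has lower energy than the configuration it came from, and we add these two inequalities.

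Apart from the gain on $Q'$, the potential terms cancel exactly. By \eqref{submod}, the edges inside $Q$ make a nonpositive contribution. Therefore
\[
\sum_{x\in Q'}\gamma_x\le\sum_{x\in Q,\ y\notin Q,\ x\sim y}(\phi_x^2+\tp_x^2+\phi_y^2+\tp_y^2).
\]
Taking expectations gives $|Q'|\,\ee(\gamma_0)\le C|\partial Q|$. Letting $Q$ grow, we see that almost surely $\gamma_x=0$ for every $x$.

It follows that $\alpha$ satisfies the same Euler--Lagrange equation as $\phi$, namely
\[
\sum_{y\sim x}(\alpha_y-\alpha_x)=\frac{d\eta_x}{dt}(\alpha_x)\qquad\text{for all }x.
\]
Suppose that $\alpha_x=\phi_x$ at some site. Subtracting the two equations gives $\sum_{y\sim x}(\phi_y-\alpha_y)=0$. All the terms are nonnegative, so $\alpha=\phi$ at the neighbors of $x$, and hence everywhere. If there is no such site, then $\alpha=\tp$ everywhere. In both cases, $\phi-\tp$ does not change sign. Thus
\[
\ee|\phi_0-\tp_0|=\ee\biggl|\frac1{|Q|}\sum_{x\in Q}(\phi_x-\tp_x)\biggr|.
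\]
The right side tends to zero as $Q$ grows, because both fields are centered.
\end{proof}

\begin{proof}[Proof for $\beta<\infty$]
Let $v:=\phi-\tp$. Almost surely $v_x\ne0$ for all $x$, and we let $\zeta_x$ be the sign of $v_x$. Let $\mk$ be the $\sigma$-algebra generated by $\mg$, $\phi+\tp$ and $|v|$. Given $\mk$, changing the sign of $\zeta_x$ amounts to exchanging $\phi_x$ and $\tp_x$.

The only part of the total energy of $\phi$ and $\tp$ that depends on $\zeta$ is $-\frac12\sum_{\{x,y\}}|v_xv_y|\zeta_x\zeta_y$. So, given $\mk$, the field $\zeta$ is a ferromagnetic Ising model. Declare each edge $e=\{x,y\}$ with $\zeta_x=\zeta_y$ to be open, independently, with probability
\[
p_e:=1-e^{-\beta|v_xv_y|}>0,
\]
and declare all other edges closed. The resulting joint law is translation invariant, and each open cluster has a sign. We use two standard properties of this Edwards--Sokal coupling~\cite[Chapter~1]{grimmett06}. Both hold conditionally on $\mk$.
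\begin{enumerate}
\item[(i)] Let $B$ be a finite set. On the event that $B$ is a union of clusters, reversing the signs in $B$ preserves the law.
\item[(ii)] Let $Q$ be a cube. Given the signs outside $Q$, the edges meeting $Q$ have the law $P^+(\,\cdot\mid D)$. Here $P^+$ is the coupling in $Q$ with plus boundary condition, and $D$ is the event that no open path of these edges joins two sites of $\partial Q$ at which $\zeta$ has opposite signs.
\end{enumerate}

\emph{Step 1: infinite clusters of opposite signs are never adjacent.} Work under the conditioning in (ii). We realize $P^+$ by sampling Ising spins with plus boundary condition, together with independent Bernoulli variables $b_e$ of mean $p_e$ that are independent of the spins. An edge is open if $b_e=1$ and its two spins agree. Let $P:=P^+(\,\cdot\mid D)$. The event $D$ occurs if $b_e=0$ on every edge leaving $Q$. So the relative entropy of $P$ with respect to $P^+$ is
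\[
-\log P^+(D)\le\Xi:=\beta\sum_{x\in Q,\ y\notin Q,\ x\sim y}|v_xv_y|.
\]

For an edge $e$ inside $Q$, let $\pi_e$ be the $P$-probability that its two endpoints are joined by open paths to boundary sites at which $\zeta$ has opposite signs. Condition on the spins and on all the Bernoulli variables except $b_e$. If the endpoints are so joined, then both carry the spin $+1$, and $D$ forces $b_e=0$. Otherwise $D$ puts no restriction on $b_e$. Hence
\[
P(b_e=1)=p_e(1-\pi_e).
\]
Relative entropy does not increase when we pass to the law of $(b_e)$, and it is superadditive with respect to a product measure. So Pinsker's inequality gives
\[
2\sum_{e\subseteq Q}p_e^2\pi_e^2\le\Xi.
\]

Let $E_e$ be the event that the endpoints of $e$ lie in infinite clusters of opposite signs. By (ii), its conditional probability is at most $\pi_e$. Therefore
\[
\sum_{e\subseteq Q}\bigl(\ee(p_e1_{E_e})\bigr)^2\le\sum_{e\subseteq Q}\ee(p_e^2\pi_e^2)\le\tfrac12\ee(\Xi)\le C|\partial Q|.
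\]
The terms on the left depend only on the direction of $e$. Letting $Q$ grow, we conclude that $\pp(E_e)=0$ for every $e$.

\emph{Step 2: all infinite clusters have the same sign.} Suppose not. Choose sites $x$ and $z$, at the smallest possible graph distance $n$, such that with positive probability $x$ lies in an infinite plus cluster and $z$ lies in an infinite minus cluster. By Step 1, $n\ge2$. Let $y$ be a neighbor of $x$ at distance $n-1$ from $z$.

By the minimality of $n$, the cluster of $y$ is almost surely finite on this event. By (i), the event still has positive probability if we also require that $\zeta_y=+1$. Given $\mk$, the signs and all the other edges, the edge $\{x,y\}$ is then open with positive probability. Opening it places $y$ in an infinite plus cluster. This contradicts the minimality of $n$.

\emph{Step 3: there is no infinite cluster.} Let $I_x$ be the indicator that the cluster of $x$ is finite. By (i), the contribution to $\ee(v_xI_xv_yI_y)$ from distinct clusters vanishes. Thus
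\[
|\ee(v_0I_0v_yI_y)|\le\|v_0\|_{L^2}\,\bigl(\ee(v_0^2I_01_{\{0\leftrightarrow y\}})\bigr)^{1/2},
\]
which tends to zero as $|y|\to\infty$. It follows that the average of $v_xI_x$ over $Q$ tends to zero in $L^2$ as $Q$ grows. Since $v$ is centered, so does the average of $v_x(1-I_x)$. By Step 2, all the nonzero terms of this last average have the same sign. Hence $\ee(|v_0|(1-I_0))=0$, and all clusters are almost surely finite.

Finally, take a finite set $B$, and reverse the signs on all the clusters that meet $B$. By (i) and Step 3, this preserves the conditional law given $\mg$. It also exchanges $\phi$ and $\tp$ on $B$. So the two interfaces have the same conditional law on every finite set.
\end{proof}

We now prove Theorem~\ref{state}. Given $\eta$, let $\phi^1$ and $\phi^2$ be independent samples from $\av{\cdot}_n$. Let $x_n$ be uniform on $\Lambda_n$ and independent of everything else. Let $\pp_n$ be the law of
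\[
(\tau_{x_n}\eta,\ \tau_{x_n}\phi^1,\ \tau_{x_n}\phi^2).
\]
We give $C^1(\rr)$ its usual Polish topology and use the product topology over sites. The first marginal of $\pp_n$ does not depend on $n$, and the heights have second moments at most $V$. So the sequence is tight. Let $\pp_*$ be a subsequential limit.

Since $|\partial\Lambda_n|=o(|\Lambda_n|)$, the law $\pp_*$ is translation invariant. By \eqref{cube} and Fatou's lemma, both of its height fields are centered. Because the first marginal is fixed, the convergence is stable in the sense of~\cite{jm81}. That is, along the subsequence,
\begin{equation}\label{stable}
\int g\,d\pp_n\to\int g\,d\pp_*
\end{equation}
for every bounded $g$ that is measurable in $\eta$ and continuous in $(\phi^1,\phi^2)$.

We claim that under $\pp_*$, the conditional law of $\phi^1$ given $(\eta,\phi^2)$ is a Gibbs measure for $\eta$. Fix a finite set $B$, and note that $x_n+B\subseteq\Lambda_n$ with probability tending to one. If $\beta<\infty$, the Gibbs average in $B$ of a bounded continuous local function is continuous in the boundary condition. So the Gibbs property in $B$ passes to the limit by \eqref{stable}. If $\beta=\infty$, the largest energy decrease obtainable by changing $\phi^1$ in $B$ is a continuous function of $\phi^1$. Applying \eqref{stable} to its minimum with $1$ shows that it vanishes under $\pp_*$. This proves the claim.

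In particular, the conditional law of $\phi^1$ given $\eta$ is a centered covariant state, so such a state exists. Given two such states, draw a sample from each, independently given $\eta$. Proposition~\ref{unique} with $\mg=\sigma(\eta)$ shows that the states are equal. Call this unique state $\mu$. When $\beta=\infty$, the proposition also shows that two independent samples from $\mu_\eta$ coincide, so $\mu_\eta$ is a point mass.

It remains to prove \eqref{conv}. Enlarge $\pp_*$ by drawing $\tp$ from $\mu_\eta$, independently of $(\phi^1,\phi^2)$ given $\eta$. Apply Proposition~\ref{unique} to $\phi^1$ and $\tp$, with $\mg=\sigma(\eta,\phi^2)$. It shows that the law of $\phi^1$ given $(\eta,\phi^2)$ is $\mu_\eta$. By symmetry, $\phi^1$ and $\phi^2$ are therefore independent samples from $\mu_\eta$. For real $h$, the average in \eqref{conv} equals
\[
\int\bigl(h(\phi^1)-\mu_\eta(h)\bigr)\bigl(h(\phi^2)-\mu_\eta(h)\bigr)\,d\pp_n.
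\]
By \eqref{stable}, this converges along the subsequence to the same integral under $\pp_*$, which is zero. Every subsequence has a further subsequence of this kind, so \eqref{conv} holds.

\section{Proof of Theorem \ref{clt}}\label{cltproof}
We first reduce to zero boundary condition. Let $s$ be the harmonic extension of the given boundary condition to $\Lambda_n$, and write the interface as $s+\phi$. Its energy in the environment $\eta$ is the elastic energy of $s$ plus the energy of $\phi$ in the environment $S_s\eta$. The first term is deterministic, and $S_s\eta$ has the law of $\eta$. So the law of $F_n-\ee(F_n)$ does not depend on the boundary condition, and we take it to be zero.

Let $\mu$ be the state of Theorem~\ref{state}, and define
\[
m(\eta)(\xi):=\mu_\eta(e^{i\xi\phi_0}).
\]
For each $\xi$, apply \eqref{conv} to the real and imaginary parts of $e^{i\xi\phi_0}$. Then integrate against the finite measure $\rho$. By dominated convergence, the hypothesis of Theorem~\ref{criterion} holds. Hence $\var(F_n)/|\Lambda_n|$ converges to
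\begin{equation}\label{sigma}
\sigma^2=\int_0^1\ee\iint K(\phi_0-\phi_0')\,\mu_\eta(d\phi)\,\mu_{\eta^\theta}(d\phi')\,d\theta,
\end{equation}
which is at most $K(0)$ and depends only on $d$, $\beta$ and $K$.

Finally, the height $\phi_0$ has second moment at most $V$ in the state $\mu$, so \eqref{charlower} also holds for $m$. By \eqref{jensen} and \eqref{spec},
\[
\sigma^2\ge|\ee\, m(\eta)|_\rho^2\ge\tfrac14\rho([-V^{-1/2},V^{-1/2}])>0.
\]
The convergence in total variation now follows from Theorem~\ref{criterion}.

\end{document}
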